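\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[title]{appendix}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\hg}{\hat g}
\newcommand{\ho}{\hat\omega}
\newcommand{\hd}{\hat d}
\newcommand{\hB}{\hat B}
\newcommand{\hR}{\hat R}
\newcommand{\hV}{\hat V}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
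\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator*{\osc}{osc}

\title{Uniformization of Type I Singularities of the Calabi Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complex manifolds that model Type~I singularities of the
Calabi flow on a compact K\"ahler manifold of dimension $n$.
A Schwarz lemma between different time slices shows that smooth blow-up
limits exist, and an $\varepsilon$-regularity theorem shows that they are
nonflat at every singular point.
Using a strict form of the Schwarz lemma and the theorem of Bera and Verma
on non-autonomous basins, we prove that every such limit is biholomorphic
to $\C^n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M$ be a compact connected K\"ahler manifold of complex dimension
$n\geq2$. For a K\"ahler form $\omega$ with metric $g$, let
$R=\tr_\omega\Ric$ be the scalar curvature.
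To find canonical metrics in a given K\"ahler class, Calabi~\cite{Calabi}
introduced the flow
\begin{equation}\label{eq:flow}
\frac{\partial\omega}{\partial t}=\ddb R,
\end{equation}
along which the energy $\int_M R^2\,dV$ does not increase.
Chen and He~\cite{CH1} proved short-time existence and showed that the
solution continues as long as the Ricci curvature is bounded.
By the work of Chen and Cheng~\cite{CC}, a bound on $R$ suffices.

On a compact Riemann surface the flow exists for all time~\cite{Chr}, and
the same has recently been shown on compact K\"ahler
surfaces~\cite{Surfaces}.
In higher dimensions, however, singularities occur.
A solution on $\C\mathbb P^{10}$ that becomes singular at a finite time $T$
is constructed in~\cite{OpenAI}. It is built from a radial self-similar
solution on $\C^{10}$, and its scalar curvature at the singular point is
asymptotic to a positive multiple of $(T-t)^{-1/2}$.

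It is therefore a basic problem to describe the singularities of
\eqref{eq:flow}. For the Ricci flow, the corresponding theory rests on
Perelman's noncollapsing and pseudolocality theorems~\cite{Perelman}.
With these tools, Enders, M\"uller, and Topping~\cite{EMT} obtained a
nonflat shrinking soliton at every singular point of a Type~I flow.
No analogue of Perelman's entropy is known for the Calabi flow, which can
collapse in infinite time~\cite{Sz}. Blow-up arguments have accordingly
assumed a bound on the Sobolev constant, as in~\cite{CH2}, or have retained
collapse as one alternative, as in~\cite{Streets2}.

A solution on $[0,T)$, with $T<\infty$, is of \emph{Type~I} if
\begin{equation}\label{eq:typeI}
\max_M|\Rm(\cdot,t)|\leq\frac{C_I}{\sqrt{T-t}}
\qquad(0\leq t<T)
\end{equation}
for some constant $C_I$. Its \emph{singular set} $S$ consists of the points
that have no neighborhood $U$ with $\sup_{U\times[0,T)}|\Rm|<\infty$.
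This set is nonempty when $T$ is a singular time.
Li, Wang, and Zheng~\cite{LWZ} proved that
$\limsup_{t\uparrow T}(T-t)\max_M R^2>0$ at a Type~I singular time.
This leaves open whether smooth blow-up limits exist, whether they are
nontrivial at each point of $S$, and which complex manifolds can arise.
We settle these three questions in every dimension.

\begin{theorem}\label{thm:main}
Let $g(t)$ be a Type~I Calabi flow on $M$. For any points $x_j\in M$ and
any scales $\lambda_j\downarrow0$, a subsequence of the pointed flows
\[
\bigl(M,\ \lambda_j^{-2}g(T+\lambda_j^4t),\ x_j\bigr)
\]
converges smoothly to a complete Calabi flow $(X,g_\infty(t),x_\infty)$,
$t\in(-\infty,0)$. Every such limit $X$ is biholomorphic to $\C^n$.
If $x_j\in S$ for all $j$, then $g_\infty(t)$ has nonconstant scalar
curvature for every $t<0$.
\end{theorem}

Since the K\"ahler class is fixed, one expects a blow-up limit to contain
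no compact curves. Theorem~\ref{thm:main} also excludes Stein manifolds
such as $\C^*\times\C^{n-1}$ and the affine quadric, which would model a
neckpinch along a Lagrangian sphere. It makes no assumption of symmetry or
self-similarity. The proof gives the following estimates for the
original flow.

\begin{theorem}\label{thm:estimates}
Let $g(t)$ be a Type~I Calabi flow on $M$. There are constants $c,A>0$ and
$\gamma\in[0,1/2)$ such that the following hold for all $t\in[0,T)$, where
$r=(T-t)^{1/4}$.
\begin{enumerate}
\item[\textup{(i)}] For $0\leq t'\leq t$, we have
$g(t)\geq c\bigl(\frac{T-t}{T-t'}\bigr)^{\gamma}g(t')$.
\item[\textup{(ii)}] We have $\inj g(t)\geq cr$, and
$\Vol_{g(t)}B_{g(t)}(x,\ell)\geq c\,\ell^{2n}$ for all $x\in M$ and
$0<\ell\leq1$.
\item[\textup{(iii)}] For every $x\in S$, the oscillation of $R(\cdot,t)$
on $B_{g(t)}(x,Ar)$ is at least $c/\sqrt{T-t}$.
\item[\textup{(iv)}] The $r$-neighborhood of $S$ in $(M,g(t))$ has volume
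at most $A(T-t)$. Moreover, $S$ is nowhere dense.
\end{enumerate}
\end{theorem}

Type~II singularities are not considered here.

Several of our tools are taken from earlier work.
The Schwarz lemma is an application of the Chern--Lu inequality~\cite{Lu}
in the manner of Yau's second-order estimate~\cite{Yau2}, which was used
for the Calabi flow in~\cite{CH1}. We apply it to two time slices, each
normalized at its own scale.
The averaging argument that bounds distances by potentials follows
Y.~Li~\cite{YLi}.
In place of pseudolocality we iterate a one-step estimate obtained by
compactness and linearization, a technique used by W.~Wang~\cite{Wang} for
a flow of symplectic surfaces.
Chau and Tam~\cite{CT} used non-autonomous dynamics to uniformize K\"ahler
manifolds by the K\"ahler--Ricci flow.

Section~\ref{sec:evolution} introduces the normalized metrics, and
Section~\ref{sec:lower} proves the Schwarz lemma and its strict form.
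We estimate the volume of balls in Section~\ref{sec:volume} and the scalar
curvature near $S$ in Section~\ref{sec:regularity}.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:uniformization}.
The appendices contain a weighted energy estimate and the form of the
Bera--Verma theorem that we use.

\section{Evolution equations and normalized metrics}\label{sec:evolution}

We record the evolution equations and rewrite the Type~I condition in
scale-invariant form. Since blow-up limits enter the proofs, we allow
complete solutions of \eqref{eq:flow} on any connected complex manifold
$X$ of dimension $n$.

Write $\Delta=\tr_\omega\ddb$ and $dV=\omega^n/n!$. Along the flow,
\begin{equation}\label{eq:evolution}
\partial_t\,dV=\Delta R\,dV,
\qquad
\partial_t|\Rm|\leq C(n)\bigl(|\nabla^4R|+|\Rm|\,|\nabla^2R|\bigr),
\end{equation}
and for every constant $c$ the function $f=R-c$ solves the linear equation
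\begin{equation}\label{eq:linear}
\partial_tf=-\Delta^2f-\langle\Ric,\ddb f\rangle
\end{equation}
(see \cite[Section~2.1]{LWZ}).

We parametrize time by the scale $r=(T-t)^{1/4}$, which ranges over an
interval $I$. Thus $I=(0,r_0]$ with $r_0=T^{1/4}$ for a flow on $[0,T)$,
and $I=(0,\infty)$ for an ancient flow. A subscript $r$ denotes evaluation
at time $T-r^4$. The \emph{normalized metrics} are
\[
\hg_r:=r^{-2}g_r,\qquad \ho_r:=r^{-2}\omega_r.
\]
Their distance, balls, volume form, Laplacian, and scalar curvature are
denoted by $\hd_r$, $\hB_r$, $d\hV_r$, $\hat\Delta_r$, and $\hR_r=r^2R_r$.

\begin{definition}\label{def:admissible}
A complete Calabi flow is \emph{admissible} if there are constants $C_m$
such that
\begin{equation}\label{eq:admissible}
|\nabla^m\Rm(\hg_r)|_{\hg_r}\leq C_m\qquad(m\geq0,\ r\in I).
\end{equation}
It has \emph{bounded geometry} if, in addition, $\inj\hg_r\geq\iota$ for
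some $\iota>0$ and all $r\in I$.
\end{definition}

\begin{theorem}[Streets \cite{Streets1}; see {\cite[Theorem~2.3]{LWZ}}]
\label{thm:smoothing}
If a Calabi flow on a compact manifold satisfies $|\Rm|\leq K$ on
$[0,\tau]$, then $|\nabla^m\Rm|\leq C(m,n)(K+t^{-1/2})^{1+m/2}$ for
$0<t\leq\tau$.
\end{theorem}

Applying this theorem on $[T-2r^4,T-r^4]$ when $2r^4\leq T$, and using
smoothness on $[0,T/2]$, we see that a Type~I flow on $M$ is admissible.

Now consider any admissible flow. Since
$r\partial_r\ho_r=-2\ho_r-4\ddb\hR_r$ is bounded with respect to $\hg_r$,
there is a constant $N$ such that
\begin{equation}\label{eq:comparable}
(r/s)^N\hg_s\leq\hg_r\leq(s/r)^N\hg_s\qquad(r\leq s).
\end{equation}
Moreover, $|R|\leq C(T-t)^{-1/2}$ is integrable in time. We may therefore
define the continuous functions $\varphi_r:=-\int_{T-r^4}^TR\,dt$. The
differences $\varphi_s-\varphi_r$ are smooth, and
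\begin{equation}\label{eq:potential}
\omega_s-\omega_r=\ddb(\varphi_s-\varphi_r),
\qquad
|\varphi_r|\leq Cr^2.
\end{equation}

Let $\B$ be the unit ball of $\C^n$. For a flow with bounded geometry, the
following facts hold for all $x\in X$ and $r\in I$, with constants
depending only on $n$, $C_m$, and $\iota$.
\begin{enumerate}
\item[(G1)] There is a holomorphic embedding $\chi:\B\to X$ with
$\chi(0)=x$ such that $\chi^*\hg_r$ is uniformly equivalent to the
Euclidean metric and all derivatives of its coefficients are bounded
\cite[Theorem~9]{WuYau}. We call $\chi$ a \emph{chart for $\hg_r$ at $x$}.
Its image contains a ball $\hB_r(x,c)$, and
$C^{-1}|z|\leq\hd_r(x,\chi(z))\leq C|z|$.
\item[(G2)] There is a smooth function $\rho$ with
$|\rho-\hd_r(x,\cdot)|+|\nabla\rho|_{\hg_r}+|\nabla^2\rho|_{\hg_r}\leq C$.
It is obtained by smoothing the distance function in these charts.
\item[(G3)] By volume comparison, there is a constant $\beta\geq1$, fixed
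from now on, such that
$\Vol_{\hg_r}\hB_r(x,\ell)\leq C\ell^{2n}e^{\beta\ell/4}$ for all $\ell>0$.
For $\ell\leq\ell_1$, this volume is at least $c(\ell_1)\ell^{2n}$.
\end{enumerate}

\begin{lemma}[Compactness]\label{lem:compactness}
Let $g(t)$ have bounded geometry, and let $x_j\in X$ and $\lambda_j\in I$.
A subsequence of the Calabi flows $g_j(t)=\lambda_j^{-2}g(T+\lambda_j^4t)$,
pointed at $x_j$, converges smoothly to a Calabi flow on $[-1,0)$ that has
bounded geometry with the same constants. If $\lambda_j\to0$, the
convergence holds on $(-\infty,0)$.
\end{lemma}

\begin{proof}
The normalized metric of $g_j$ at scale $r$ is $\hg_{\lambda_jr}$. Hence the
curvature, its derivatives, and the injectivity radius of $g_j$ are
uniformly controlled on compact time intervals, as are all derivatives of
$\partial_tg_j$. Hamilton's compactness argument~\cite{Hamilton} applies
(see also~\cite{Streets1}). The complex structures are parallel and
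independent of time, so they subconverge smoothly as well.
\end{proof}

\section{A lower bound for the evolving metric}\label{sec:lower}

The left inequality in \eqref{eq:comparable} would allow the normalized
metric to degenerate as $r\downarrow0$. We show that it must instead expand
at a definite rate.

\begin{theorem}\label{thm:expansion}
If a Calabi flow has bounded geometry, then there are constants
$\alpha\in(0,1]$ and $C$ such that
\begin{equation}\label{eq:expansion}
\hg_s\leq C(r/s)^{2\alpha}\,\hg_r
\qquad\text{for all }r\leq s\text{ in }I.
\end{equation}
\end{theorem}

We first prove this estimate with $\alpha=0$, which requires no bound on
the injectivity radius.

\begin{lemma}[Schwarz lemma]\label{lem:schwarz}
For an admissible flow there is a constant $A_1\geq2$ such that
$\hg_s\leq A_1^2\,\hg_r$ for all $r\leq s$ in $I$.
\end{lemma}

\begin{proof}
Set $u=\tr_{\ho_r}\ho_s$ and $\psi=s^{-2}(\varphi_s-\varphi_r)$.
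Both normalized metrics have curvature bounded by $C_0$, so the Chern--Lu
inequality gives
\[
\hat\Delta_r\log u\geq-\Lambda-\Lambda u,
\qquad \Lambda=\Lambda(n,C_0).
\]
By \eqref{eq:potential}, we have $|\psi|\leq C$ and
\[
\hat\Delta_r\psi=\frac{r^2}{s^2}\tr_{\omega_r}(\omega_s-\omega_r)
=u-n\frac{r^2}{s^2}\geq u-n.
\]
Thus $G:=\log u+(\Lambda+1)\psi$ satisfies
$\hat\Delta_rG\geq u-\Lambda'$, where $\Lambda'=\Lambda+n(\Lambda+1)$.
The function $G$ is bounded by \eqref{eq:comparable}. The Omori--Yau
maximum principle~\cite{Yau1} provides points $y_k$ with $G(y_k)\to\sup G$
and $\limsup\hat\Delta_rG(y_k)\leq0$. Then $\limsup u(y_k)\leq\Lambda'$,
and hence
\[
\sup u\leq\Lambda'\exp\bigl(2(\Lambda+1)\sup|\psi|\bigr).
\]
This bound is independent of $r$ and $s$.
\end{proof}

A loop that is short at one scale is therefore short at all larger scales.
On a compact manifold this prevents collapse.

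\begin{proposition}\label{prop:injectivity}
A Type~I Calabi flow on $M$ has bounded geometry.
\end{proposition}

\begin{proof}
By the curvature bound, there is $\ell_0>0$ such that the exponential map
of every $\hg_s$ is nonsingular on the tangent balls of radius $\ell_0$.
We may assume that $\ell_0\leq\inj\hg_{r_0}$. By Klingenberg's lemma, it
suffices to show that $\hg_r$ has no nonconstant geodesic loop of length
less than $\ell_0/A_1$.

Suppose that $\Gamma$ is such a loop, based at $x$. By
Lemma~\ref{lem:schwarz}, its $\hg_s$-length is less than $\ell_0$ for every
$s\in[r,r_0]$. It therefore lifts under the exponential map $\exp_x^s$ of
$\hg_s$ to a unique path in $T_xM$ starting at $0$. Let $e(s)$ be the
endpoint of the lift. The lift solves an ordinary differential equation
depending smoothly on $s$, so $e$ is continuous, and $\exp_x^s(e(s))=x$.

The set $\{s\in[r,r_0]:e(s)=0\}$ is closed. It is also open, because the
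maps $\exp_x^s$, $s\in[r,r_0]$, are injective on a common neighborhood of
$0$. It contains $r_0$, since $\Gamma$ is shorter than $\inj\hg_{r_0}$.
Hence $e(r)=0$. But $\Gamma$ is a nonconstant geodesic of $\hg_r$, so its
lift at $s=r$ is a nontrivial segment. This is a contradiction.
\end{proof}

To obtain a positive exponent, we rule out tangent vectors whose normalized
length stays bounded. We write $|v|_r$ for the $\hg_r$-norm of a
$(1,0)$-vector $v$.

\begin{lemma}\label{lem:no-neutral}
Let $g(t)$ have bounded geometry, with $I=(0,1]$. Then
$\sup_{r\in I}|v|_r=\infty$ for every nonzero tangent vector $v$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of points that carry a vector $v\neq0$ with
$\sup_r|v|_r<\infty$, and suppose that $Z\neq\emptyset$. Set
\[
\psi_s:=s^{-2}\varphi_s,\qquad \psi:=\limsup_{k\to\infty}\psi_{1/k}.
\]
These functions are uniformly bounded by \eqref{eq:potential}. Fix $x\in Z$
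and such a vector $v$ at $x$, normalized by $\sup_r|v|_r=1$. The constants
below are independent of $x$ and $v$.

\smallskip
\noindent\emph{Step 1. A holomorphic disc.}
For each $r$, restricting a chart for $\hg_r$ at $x$ to a complex line gives
a holomorphic map $F_r$ from the unit disc to $X$ with
\[
F_r(0)=x,\qquad F_r'(0)=c_1v,\qquad |F_r'|_r\leq C.
\]
By Lemma~\ref{lem:schwarz}, $|F_r'|_s\leq A_1C$ for all $s\in[r,1]$. Since
$\hg_1$ is complete, a subsequence converges as $r\downarrow0$ to a
holomorphic disc $F$ with $F(0)=x$, $F'(0)=c_1v$, and
\begin{equation}\label{eq:disc-upper}
|F'|_s\leq A_1C\qquad\text{for all }s\in(0,1].
\end{equation}

Choose $s_v$ with $|v|_{s_v}\geq1/2$. Lemma~\ref{lem:schwarz} gives
$|v|_s\geq1/(2A_1)$ for $s\leq s_v$. By \eqref{eq:disc-upper}, $F$ maps a
disc of fixed radius into a chart for $\hg_s$ at $x$. The Cauchy estimates
in this chart provide constants $\delta\in(0,1)$ and $c_2>0$ such that
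\begin{equation}\label{eq:disc-lower}
|F'(\zeta)|_s\geq c_2\qquad(|\zeta|\leq\delta,\ s\leq s_v).
\end{equation}
By \eqref{eq:disc-upper} and \eqref{eq:disc-lower}, $F(\zeta)\in Z$ whenever
$|\zeta|\leq\delta$.

\smallskip
\noindent\emph{Step 2. A mean value inequality.}
Pull back \eqref{eq:potential} by $F$ and let $r\downarrow0$. We have
$\varphi_r\to0$ uniformly, and $F^*\omega_r=r^2F^*\ho_r\to0$ by
\eqref{eq:disc-upper}. Dividing by $s^2$, we obtain
\[
\ddb(\psi_s\circ F)=F^*\ho_s
\]
in the sense of distributions. By \eqref{eq:disc-lower}, there is $c_3>0$
such that
\[
\frac1{2\pi}\int_0^{2\pi}\psi_s\bigl(F(\delta e^{\sqrt{-1}\theta})\bigr)\,d\theta
\geq\psi_s(x)+c_3\qquad(s\leq s_v).
\]
Take $s=1/k$ and pass to the upper limit. By Fatou's lemma for uniformly
bounded functions, the same inequality holds for $\psi$. Since the circle
is mapped into $Z$, we conclude that $\sup_Z\psi\geq\psi(x)+c_3$ for every
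$x\in Z$. This is impossible, because $\psi$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
We claim that there is an integer $K\geq2$ such that
$\hg_s\leq\frac14\hg_{s/K}$ for all $s\in I$. Otherwise, for each $j\geq2$
there are a scale $s_j$ and a vector $v_j$ at a point $x_j$ with
$|v_j|_{s_j}=1$ and $|v_j|_{s_j/j}<2$. By Lemma~\ref{lem:schwarz},
\[
|v_j|_r\leq2A_1\qquad(s_j/j\leq r\leq s_j).
\]
Apply Lemma~\ref{lem:compactness} with $\lambda_j=s_j$. The vectors
subconverge to a vector $v$ on the limit with $|v|_1=1$ and
$|v|_r\leq2A_1$ for all $r\in(0,1]$. This contradicts
Lemma~\ref{lem:no-neutral}.

Given $r\leq s$, choose $k\geq0$ with $K^{-k-1}<r/s\leq K^{-k}$. The claim
and Lemma~\ref{lem:schwarz} give $\hg_s\leq4^{-k}A_1^2\,\hg_r$. This proves
\eqref{eq:expansion} with $\alpha=\log2/\log K$.
\end{proof}

Part~(i) of Theorem~\ref{thm:estimates} follows from
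Proposition~\ref{prop:injectivity} and Theorem~\ref{thm:expansion}, with
$\gamma=(1-\alpha)/2$.

\section{A lower bound for the volume of balls}\label{sec:volume}

In this section and the next, $g(t)$ is a Type~I flow on $M$.
Proposition~\ref{prop:injectivity} controls balls of radius comparable to
$r$. To treat larger balls, we compare $g_r$ with the metric at an earlier
time.

\begin{lemma}\label{lem:volume}
There are constants $A_0,c>0$ such that
$\Vol_{g_r}\hB_s(x,A_0)\geq cs^{2n}$ for all $x\in M$ and $r\leq s$.
\end{lemma}

\begin{proof}
Let $\rho$ be given by (G2) for $\hg_s$ and $x$, and set $\eta=e^{-b\rho}$,
where $b\in\{\beta/2,\beta\}$. Then
$-C\eta\,\ho_s\leq\ddb\eta\leq C\eta\,\ho_s$. By
Theorem~\ref{thm:expansion}, at time $T-r^4$ we have
\[
|\Delta\eta|\leq C\eta\,r^{-2}\tr_{\ho_r}\ho_s
\leq C\eta\,r^{-2}(r/s)^{2\alpha}.
\]
Since $\frac d{dt}\int\eta\,dV=\int R\,\Delta\eta\,dV$ and $|R|\leq Cr^{-2}$,
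it follows that
\[
\left|\frac d{dr}\log\int_M\eta\,dV_r\right|\leq\frac Cr\Bigl(\frac rs\Bigr)^{2\alpha}.
\]
The integral of the right-hand side over $(0,s]$ is a constant. Using (G3)
at $r=s$, we obtain
\[
C^{-1}s^{2n}\leq\int_Me^{-b\hd_s(x,\cdot)}\,dV_r\leq Cs^{2n}
\qquad(r\leq s).
\]
The upper bound for $b=\beta/2$ shows that the complement of $\hB_s(x,A_0)$
contributes at most $Ce^{-\beta A_0/2}s^{2n}$ to the integral with
$b=\beta$. The lemma follows when $A_0$ is large.
\end{proof}

\begin{lemma}\label{lem:distance}
If $r\leq s$ and $\hd_s(x,y)\leq1$, then $d_{g_r}(x,y)\leq Cs$.
\end{lemma}

\begin{proof}
Set $f=d_{g_r}(x,\cdot)$. For $\sigma\in[r,s]$, the bound
$|df|_{g_r}\leq1$ and \eqref{eq:potential} give
\[
|df|^2_{\hg_\sigma}\leq C\sigma^2\tr_{\omega_\sigma}\omega_r,
\qquad
\tr_{\omega_\sigma}\omega_r
=n+\hat\Delta_\sigma\frac{\varphi_r-\varphi_\sigma}{\sigma^2}.
\]
Fix $z\in M$, and let $\rho$ be given by (G2) for $\hg_\sigma$ and $z$.
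Multiply the second identity by $e^{-\beta\rho}$ and integrate by parts.
Since $|\varphi_r-\varphi_\sigma|\leq C\sigma^2$, we get
$\int_{\hB_\sigma(z,A_1)}|df|^2_{\hg_\sigma}\,d\hV_\sigma\leq C\sigma^2$.
The Poincar\'e inequality~\cite{Buser} then yields
\begin{equation}\label{eq:poincare}
\inf_{a\in\R}\int_{\hB_\sigma(z,A_1)}|f-a|\,d\hV_\sigma\leq C\sigma.
\end{equation}

Let $m_\sigma(z)$ be the mean of $f$ over $\hB_\sigma(z,1)$ with respect to
$d\hV_\sigma$. If $\max\{r,\sigma/2\}\leq\sigma'\leq\sigma$, then
$\hB_{\sigma'}(z,1)\subset\hB_\sigma(z,A_1)$ by Lemma~\ref{lem:schwarz}, and
the two volume forms are comparable by \eqref{eq:comparable}. Thus
\eqref{eq:poincare} and (G3) give
$|m_\sigma(z)-m_{\sigma'}(z)|\leq C\sigma$. Summing over dyadic scales and
using $|m_r(z)-f(z)|\leq r$, we obtain $|m_s(z)-f(z)|\leq Cs$.

Finally, $\hB_s(y,1)\subset\hB_s(x,A_1)$, so \eqref{eq:poincare} also gives
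$|m_s(x)-m_s(y)|\leq Cs$. Hence $f(y)=f(y)-f(x)\leq Cs$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimates}\,\textup{(ii)}]
The injectivity radius bound is Proposition~\ref{prop:injectivity}.
Applying Lemma~\ref{lem:distance} along a geodesic, we find a constant $A_2$
such that $\hB_s(x,A_0)\subset B_{g_r}(x,A_2s)$ whenever $r\leq s$.
If $\ell\leq A_2r$, the volume bound follows from (G3).
If $A_2r\leq\ell\leq A_2r_0$, it follows from Lemma~\ref{lem:volume} with
$s=\ell/A_2$. Decreasing $c$ covers any remaining $\ell\leq1$.
\end{proof}

\section{The scalar curvature near singular points}\label{sec:regularity}

We show that a point is regular if the scalar curvature is nearly constant
around it at a single scale. For $x\in M$ and $r\in I$, define
\[
E(x,r):=\min_{c\in\R}\int_M|\hR_r-c|^2\,e^{-\beta\hd_r(x,\cdot)}\,d\hV_r.
\]
The minimum is attained at the weighted mean of $\hR_r$. In particular, $E$
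is continuous in $x$.

\begin{theorem}\label{thm:regularity}
There is $\varepsilon>0$ such that $E(x,r)\geq\varepsilon$ for all $x\in S$
and all $r\in I$.
\end{theorem}

The proof uses two linear estimates for \eqref{eq:linear}. The first is the
interior estimate for uniformly parabolic equations with smooth
coefficients~\cite{Eidelman}. In a chart, it bounds every derivative of a
solution at $(y,t)$ by the $L^2$ norm of the solution on a backward
parabolic neighborhood of $(y,t)$. The second is the following weighted
estimate, which is proved in Appendix~\ref{app:weighted}.

\begin{lemma}\label{lem:weighted}
Let $g(t)$, $t\in[t_0,t_1]$, be a complete Calabi flow with $t_1-t_0\leq1$.
Suppose that $g(t_0)$ satisfies \textup{(G2)} and that
\[
L^{-1}g(t_0)\leq g(t)\leq Lg(t_0),\qquad
|\nabla^m\Rm(g(t))|\leq L\quad(m=0,1,2).
\]
Set $w=e^{-\beta d_{g(t_0)}(x,\cdot)}$. If $f$ is a smooth solution of
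\eqref{eq:linear} such that $\int f^2w\,dV$ is bounded in time, then
\[
\int f^2w\,dV\Big|_{t}\leq C\int f^2w\,dV\Big|_{t_0}
\qquad(t_0\leq t\leq t_1),
\]
where $C$ depends only on $n$, $\beta$, $L$, and the constant in
\textup{(G2)}.
\end{lemma}

\begin{proposition}\label{prop:one-step}
There are $K\geq4$ and $\varepsilon>0$ such that $E(x,r)\leq\varepsilon$
implies
\[
E(x,r/K)\leq K^{-5}E(x,r).
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:expansion}, every sufficiently large $K\geq4$ satisfies
\begin{equation}\label{eq:K-large}
\hg_{r/K}\geq4\hg_r\qquad(r\in I).
\end{equation}
Fix such a $K$, and suppose that no $\varepsilon$ has the stated property.
Then there are $x_j$ and $r_j$ such that
\[
E_j:=E(x_j,r_j)\to0,\qquad E(x_j,r_j/K)>K^{-5}E_j.
\]
We shall deduce an upper bound for $K$. Constants denoted by $C$ are
independent of $K$, while $C_K$ may depend on it.

\smallskip
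\noindent\emph{Step 1. Rescaling.}
Set $g_j(t)=r_j^{-2}g(T+r_j^4t)$ and $t_1=-K^{-4}$. Let $R_j$ and $dV_j$ be
the scalar curvature and volume form of $g_j$, and let $c_j$ attain the
minimum in $E_j$. Write $d_j$ and $d_j'$ for the distances from $x_j$ with
respect to $g_j(-1)$ and $g_j(t_1)$.

If $E_j=0$, then Lemma~\ref{lem:weighted} gives $R_j\equiv c_j$ on
$[-1,t_1]$, so that $E(x_j,r_j/K)=0$. Hence $E_j>0$, and we may set
$f_j=E_j^{-1/2}(R_j-c_j)$. This function solves \eqref{eq:linear}. By
\eqref{eq:admissible}, \eqref{eq:comparable}, and Lemma~\ref{lem:weighted},
\begin{equation}\label{eq:fj}
\int_Mf_j^2e^{-\beta d_j}\,dV_j\leq
\begin{cases}
C,& -1\leq t\leq-1/2,\\
C_K,& -1\leq t\leq t_1.
\end{cases}
\end{equation}

\smallskip
\noindent\emph{Step 2. A static limit.}
By Lemma~\ref{lem:compactness}, a subsequence of $(M,g_j,x_j)$ converges to
a flow $(X,g_\infty,x_\infty)$. Since $E_j\to0$, \eqref{eq:fj} shows that
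its scalar curvature is constant on $X\times[-1,t_1]$. Thus
$g_\infty(t)=g_\infty(-1)$ on this interval, and the bounds on the geometry
of these metrics do not depend on $K$. Let $d$ be the distance from
$x_\infty$ with respect to $g_\infty(-1)$.

By the interior estimate, a subsequence of $f_j$ converges smoothly on
compact subsets of $X\times(-1,t_1]$ to a solution $f$ of
\eqref{eq:linear}. By Fatou's lemma, $f$ satisfies \eqref{eq:fj} with the
weight $e^{-\beta d}$. Apply Lemma~\ref{lem:weighted} again, now to the
static flow and starting from $t_0=-1/2$. This gives
\[
\int_Xf^2e^{-\beta d}\,dV\leq C\qquad(-1/2\leq t\leq t_1).
\]
The interior estimate on $[t_1-1/4,t_1]$ yields
$|\nabla f(\cdot,t_1)|\leq Ce^{\beta d/2}$. Therefore
\begin{equation}\label{eq:f-growth}
|f(\cdot,t_1)-f(x_\infty,t_1)|\leq Cd\,e^{\beta d/2}.
\end{equation}

\smallskip
\noindent\emph{Step 3. The estimate at scale $r_j/K$.}
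From now on all functions and measures are evaluated at time $t_1$. Since
$\hg_{r_j/K}=K^2g_j(t_1)$, we have
\[
K^{-5}<\frac{E(x_j,r_j/K)}{E_j}
\leq K^{2n-4}\int_M|f_j-f_j(x_j)|^2e^{-\beta Kd_j'}\,dV_j.
\]
By \eqref{eq:K-large}, $Kd_j'\geq2d_j$. The numbers $f_j(x_j)$ are bounded
by $C_K$, and so is $\int e^{-\beta d_j}dV_j$. Hence \eqref{eq:fj} shows that
the region $\{d_j>D\}$ contributes at most $C_Ke^{-\beta D}$ to the
right-hand side. Let first $j\to\infty$ and then $D\to\infty$. Using
\eqref{eq:f-growth} and $K\geq4$, we obtain
\[
K^{-5}\leq CK^{2n-4}\int_Xd^2e^{-3\beta Kd/4}\,dV\leq CK^{-6}.
\]
The last inequality follows from (G3) by summing over the shells
$\{k\leq Kd<k+1\}$. Thus $K\leq C$, and the proposition holds for every
larger $K$ that satisfies \eqref{eq:K-large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
Let $K$ and $\varepsilon$ be given by Proposition~\ref{prop:one-step}.
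Suppose that $E(x,s)<\varepsilon$ for some $s$. The same inequality then
holds at every point $y$ of a neighborhood of $x$. With $s_k=K^{-k}s$,
iteration gives $E(y,s_k)\leq\varepsilon K^{-5k}$.

Rescale the flow by $s_k$, and apply Lemma~\ref{lem:weighted} and the
interior estimate to the scalar curvature minus the minimizing constant.
For $r\in[s_{k+1}/2,s_k/2]$ and $m\in\{2,4\}$, we obtain
\[
|\nabla^mR|(y,T-r^4)\leq Cs_k^{-2-m}E(y,s_k)^{1/2}
\leq Cr^{-2-m}(r/s)^{5/2}.
\]
These intervals cover $(0,s/2]$. Since $|dt|=4r^3\,dr$, it follows that
\[
\int_{T-(s/2)^4}^T|\nabla^2R|(y,t)\,dt\leq C,
\qquad
\int_{T-(s/2)^4}^T|\nabla^4R|(y,t)\,dt\leq Cs^{-2}.
\]
By \eqref{eq:evolution} and Gronwall's inequality,
$|\Rm|(y,t)\leq Cs^{-2}$ for $T-(s/2)^4\leq t<T$. Hence $x\notin S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimates}\,\textup{(iii)} and \textup{(iv)}]
Let $x\in S$ and $|c|\leq\max_M|\hR_r|$. Since $\hR_r$ is uniformly bounded,
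(G3) gives a constant $A$ such that the complement of $\hB_r(x,A)$
contributes at most $\varepsilon/2$ to the integral defining $E(x,r)$.
By Theorem~\ref{thm:regularity},
\begin{equation}\label{eq:concentration}
\int_{\hB_r(x,A)}|\hR_r-c|^2\,d\hV_r\geq\frac\varepsilon2.
\end{equation}
Taking $c=\hR_r(x)$ proves (iii).

Taking $c=0$ gives $\int_{B_{g_r}(x,Ar)}R^2\,dV\geq\frac12\varepsilon r^{2n-4}$.
Since $\int_MR^2\,dV$ does not increase, a maximal disjoint family of such
balls centered in $S$ has at most $Cr^{4-2n}$ members. The concentric balls
of radius $(2A+1)r$ cover the $r$-neighborhood of $S$. This neighborhood
therefore has volume at most $Cr^4=C(T-t)$.

Finally, suppose that $S$ contains an open neighborhood $U$ of a point $x$.
By Theorem~\ref{thm:expansion}, the $\hg_{r_0}$-diameter of $\hB_s(x,A_0)$
tends to zero with $s$. Fix $s$ so that this ball lies in $U$.
Lemma~\ref{lem:volume} gives $cs^{2n}\leq\Vol_{g_r}S\leq Cr^4$ for all
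$r\leq s$, which is false for small $r$. This proves (iv), after enlarging
$A$ if necessary.
\end{proof}

\section{Uniformization of Type I models}\label{sec:uniformization}

It remains to identify the complex structure of the limit. The argument
applies to any ancient solution with bounded geometry in the sense of
Definition~\ref{def:admissible}.

\begin{theorem}\label{thm:ancient}
If $X$ carries an ancient Calabi flow with bounded geometry, then $X$ is
biholomorphic to $\C^n$.
\end{theorem}

We use the following solution of Bedford's conjecture.

\begin{theorem}[Bera--Verma \cite{BV}]\label{thm:BV}
Let $F_0,F_1,\dots$ be holomorphic automorphisms of $\C^n$, $n\geq2$.
Suppose that $a|z|\leq|F_k(z)|\leq b|z|$ for all $k$ and all $z\in\B$,
where $0<a<b<1$. Then the basin
$\{z\in\C^n:F_k\circ\dots\circ F_0(z)\to0\}$ is biholomorphic to $\C^n$.
\end{theorem}

By a reduction due to Forn\ae ss and Stens\o nes~\cite{FS}, which we recall
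in Appendix~\ref{app:basins}, this theorem has the following consequence.

\begin{corollary}\label{cor:basin}
Let $X$ be the increasing union of the images of holomorphic embeddings
$\chi_k:\B\to X$, $k\geq0$. Suppose that the maps
$f_k=\chi_{k+1}^{-1}\circ\chi_k$ satisfy
$a|z|\leq|f_k(z)|\leq\frac12|z|$ on $\B$ for some $a>0$. Then $X$ is
biholomorphic to $\C^n$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:ancient}]
Fix $p\in X$ and a large number $K$. For $k\geq0$, set $r_k=K^k$, and let
$\chi_k$ be a chart for $\hg_{r_k}$ at $p$. By Theorem~\ref{thm:expansion}
and (G1),
\[
\hd_{r_{k+1}}(p,\chi_k(z))\leq CK^{-\alpha}\hd_{r_k}(p,\chi_k(z))
\leq CK^{-\alpha}|z|\qquad(z\in\B).
\]
If $K$ is sufficiently large, (G1) shows that
$\chi_k(\B)\subset\chi_{k+1}(\B)$ and that $f_k=\chi_{k+1}^{-1}\circ\chi_k$
satisfies $|f_k(z)|\leq\frac12|z|$. In the other direction,
\eqref{eq:comparable} gives
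\[
|f_k(z)|\geq c\,\hd_{r_{k+1}}(p,\chi_k(z))
\geq cK^{-N/2}\hd_{r_k}(p,\chi_k(z))\geq a|z|,
\]
with $a>0$ independent of $k$. For every $y\in X$, we have
$\hd_{r_k}(p,y)\leq CK^{-k\alpha}\hd_1(p,y)\to0$, so $y\in\chi_k(\B)$ for
large $k$. Corollary~\ref{cor:basin} now applies.
\end{proof}

In particular, we obtain the complex structure of shrinking solitons.

\begin{corollary}\label{cor:soliton}
Let $g(t)=\sqrt{-t}\,\Phi_t^*g$, $t<0$, be a Calabi flow on $X$, where the
maps $\Phi_t$ are biholomorphisms. Suppose that $g$ is complete and has
positive injectivity radius, and that its curvature tensor is bounded
together with each of its derivatives. Then $X$ is biholomorphic to $\C^n$.
\end{corollary}

\begin{proof}
Every normalized metric is isometric to $g$, so Theorem~\ref{thm:ancient}
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:injectivity}, the flow has bounded geometry.
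Lemma~\ref{lem:compactness} gives a subsequential limit, and every smooth
limit is an ancient flow with bounded geometry. By
Theorem~\ref{thm:ancient}, it is biholomorphic to $\C^n$.

Suppose that $x_j\in S$, and fix $t=-r^4<0$. Apply
Theorem~\ref{thm:estimates}\,(iii) at scale $\lambda_jr$ and let
$j\to\infty$. We obtain
\[
\osc_{\overline{B}_{g_\infty(t)}(x_\infty,Ar)}R(g_\infty(t))\geq cr^{-2}>0.
\]
Hence the scalar curvature of $g_\infty(t)$ is not constant.
\end{proof}

\begin{appendices}

\section{The weighted energy estimate}\label{app:weighted}

\begin{proof}[Proof of Lemma~\ref{lem:weighted}]
Let $\rho$ be given by (G2) for $g(t_0)$, and set $\eta=e^{-\beta\rho/4}$,
so that $\eta^4$ is comparable to $w$. Choose a smooth function
$\xi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
For $D\geq1$, set $\theta=\xi(\rho/D)\eta$. The metrics are uniformly
equivalent, and the K\"ahler Laplacian involves no derivatives of the
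metric. Therefore
\[
0\leq\theta\leq\eta,\qquad
|\nabla\theta|+|\Delta\theta|+|\nabla\eta|\leq C\eta,
\]
uniformly in $t$ and $D$. By \eqref{eq:evolution} and \eqref{eq:linear},
\[
\frac d{dt}\int f^2\theta^4\,dV
=\int\Bigl(-2\Delta(f\theta^4)\Delta f
-2f\theta^4\langle\Ric,\ddb f\rangle+f^2\theta^4\Delta R\Bigr)dV.
\]
In the first term we use
$|\Delta(f\theta^4)-\theta^4\Delta f|
\leq C(\theta^3\eta|\nabla f|+\theta^2\eta^2|f|)$. In the second we
integrate by parts once. Young's inequality gives
\[
\frac d{dt}\int f^2\theta^4\,dV
\leq-\int\theta^4(\Delta f)^2\,dV
+C\int\theta^2\eta^2|\nabla f|^2\,dV+C\int\eta^4f^2\,dV.
\]
Another integration by parts yields
\[
\int\theta^2\eta^2|\nabla f|^2\,dV
\leq C\int\bigl(\theta^2\eta^2|f|\,|\Delta f|
+\theta\eta^3|f|\,|\nabla f|\bigr)dV.
\]
After absorbing the gradient term, the left-hand side is at most
$\delta\int\theta^4(\Delta f)^2dV+C_\delta\int\eta^4f^2dV$ for any
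$\delta>0$. Thus
\[
\frac d{dt}\int f^2\theta^4\,dV\leq C\int f^2\eta^4\,dV.
\]
Integrate in time, let $D\to\infty$, and apply Gronwall's inequality.
\end{proof}

\section{Abstract basins of attraction}\label{app:basins}

We deduce Corollary~\ref{cor:basin} from Theorem~\ref{thm:BV}, following
\cite{FS}. Let $\B_\delta$ denote the ball of radius $\delta$ about the
origin of $\C^n$.

\begin{proof}[Proof of Corollary~\ref{cor:basin}]
Choose an integer $m\geq1$ with $2^{-m}\leq a/2$.

\smallskip
\noindent\emph{Step 1. Approximation by automorphisms.}
Let $\mathcal G$ be the connected Lie group of invertible $m$-jets of
holomorphic maps $(\C^n,0)\to(\C^n,0)$. By the Cauchy estimates and the
lower bound on $f_k$, the jets of the maps $f_k$ lie in a compact subset of
$\mathcal G$. Since $n\geq2$, every homogeneous polynomial vector field on
$\C^n$ is a finite sum of complete homogeneous fields of the same
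degree~\cite{AL}. The Lie algebra of $\mathcal G$ is therefore spanned by
the jets of complete fields $V_1,\dots,V_q$ vanishing at $0$. The jets of
the automorphisms
\[
\exp(\tau_1V_1)\circ\dots\circ\exp(\tau_qV_q),\qquad|\tau_i|\leq1,
\]
cover a neighborhood of the identity, and a compact subset of $\mathcal G$
lies in a finite power of this neighborhood. Hence there are automorphisms
$F_k$, belonging to a fixed compact family, with the same $m$-jets as
$f_k$.

There are then constants $\delta\in(0,1)$ and $C$ such that, on $\B_\delta$,
the maps $F_k^{-1}$ are $(2/a)$-Lipschitz and
\[
\tfrac a2|z|\leq|F_k(z)|\leq\tfrac34|z|,
\qquad
|F_k^{-1}(f_k(z))-z|\leq C|z|^{m+1}.
\]
By Theorem~\ref{thm:BV}, applied after a dilation, the basin $\Omega$ of the
sequence $(F_k)$ is biholomorphic to $\C^n$.

\smallskip
\noindent\emph{Step 2. Conjugation.}
Choose $\varepsilon\leq\delta/2$ with $2C\varepsilon^m\leq1$. For $k<l$,
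define
\[
\Phi_{l,l}=\mathrm{id},\qquad
\Phi_{k,l}=F_k^{-1}\circ\Phi_{k+1,l}\circ f_k.
\]
We claim that $|\Phi_{k,l}(z)-z|\leq2C|z|^{m+1}$ on $\B_\varepsilon$. If
this holds for $k+1$, then $\Phi_{k+1,l}(f_k(z))\in\B_\delta$, and
\[
|\Phi_{k,l}(z)-z|\leq\frac2a\cdot2C\,\frac{|z|^{m+1}}{2^{m+1}}+C|z|^{m+1}
\leq2C|z|^{m+1}.
\]
The claim follows by downward induction on $k$. Let $l\to\infty$ along a
diagonal subsequence. We obtain holomorphic maps $\Phi_k$ on
$\B_\varepsilon$ with
\[
F_k\circ\Phi_k=\Phi_{k+1}\circ f_k,\qquad
|\Phi_k(z)-z|\leq2C|z|^{m+1}.
\]
After decreasing $\varepsilon$, each $\Phi_k$ is injective and
$\B_{\varepsilon/2}\subset\Phi_k(\B_\varepsilon)\subset\B_\delta$.

Since $|f_k(z)|\leq\frac12|z|$, the sets $\chi_k(\B_\varepsilon)$ increase
and exhaust $X$. The formula
\[
\Psi(\chi_k(z))=(F_{k-1}\circ\dots\circ F_0)^{-1}\bigl(\Phi_k(z)\bigr),
\qquad z\in\B_\varepsilon,
\]
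therefore defines an injective holomorphic map $\Psi:X\to\C^n$. The two
inclusions for $\Phi_k(\B_\varepsilon)$ show that its image is $\Omega$.
\end{proof}

\end{appendices}

\end{document}
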